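# Chaotic and quasiperiodic partially localized solutions of Δu − u + u^p = 0

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wei asked whether every positive solution of $\Delta u-u+u^p=0$ in $\mathbb R^n$ that decays in all directions but one is periodic in the remaining direction. We show that the answer is no. For $n\ge7$ and all subcritical $p$ close to the Sobolev exponent, we construct solutions in which a front carries an arbitrarily prescribed pattern of bumps. In particular, the translation flow has positive entropy. We also construct quasiperiodic solutions, which answers a question of Poláčik and Valdebenito. For $3\le n\le6$ both results hold for slightly supercritical $p$.

## 1. Introduction

Write $X=(x,z)\in\mathbb R^{n-1}\times\mathbb R$ and consider

$$\Delta u-u+u^p=0,\qquad u>0\ \text{ in }\mathbb R^n,\qquad \lim_{|x|\to\infty}\sup_z u(x,z)=0. \tag{1.1}$$

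For subcritical $p$, three kinds of solutions are known: the ground state in $\mathbb R^n$; the *front* $w(x)$, which is the ground state in $\mathbb R^{n-1}$; and Dancer's $z$-periodic solutions [D]. They correspond to the sphere, the cylinder and the Delaunay surfaces of constant mean curvature (CMC) theory. This analogy guided the constructions of multiple-end solutions by Malchiodi [Ma], del Pino–Kowalczyk–Pacard–Wei [DKPW] and Santra–Wei [SW].

The structure theory of CMC surfaces rests on the theorems of Korevaar, Kusner and Solomon [KKS]. For properly embedded surfaces of finite topology, every end is asymptotically Delaunay, and a surface with two ends is Delaunay. Two questions ask whether (1.1) is similarly rigid.

1. Is every solution of (1.1), other than the ground state, periodic in $z$? This was raised by Wei [W]. It is stated for subcritical $p$, and called Wei's conjecture, in [LL].
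2. Does (1.1) have solutions that are quasiperiodic and not periodic in $z$? This open problem is posed by Poláčik and Valdebenito [PV2, §1].

**Previous results.** Symmetry in $x$ was proved under additional hypotheses in [GMX, FMR]. Ao–Lv–Wang [ALW] and Liao–Lv [LL] showed that widely separated ground states on a line are asymptotically equally spaced. The strongest result is due to Wei and Yang [WY], who classified all solutions for $n=2$, $p=3$ and answered Question 1 affirmatively in that case. Quasiperiodic solutions were constructed in [PV1] for specially designed nonlinearities. That method needs a front of Morse index at least two, so it cannot apply to $u^p-u$.

**New results.** Let $n\ge3$ and put

$$m=n-2,\quad p_*=\frac{n+2}{n-2},\quad U(Y)=\Big(1+\frac{|Y|^2}{nm}\Big)^{-m/2},\quad U_t=t^{-m/2}U(\cdot/t).$$

Then $-\Delta U_t=U_t^{p_*}$. Let $-\omega^2$ be the negative eigenvalue of $L=-\Delta_x+1-pw^{p-1}$. Call $p$ **admissible** if

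$$p<p_*\ \text{ when } n\ge7,\qquad p>p_*\ \text{ when }3\le n\le 6 .$$

The symbol $o(1)$ refers to $p\to p_*$. The scale $\varepsilon=\varepsilon(p)\to0$ is defined in (2.1).

**Theorem A.** *Let $n\ge3$, and let $p$ be admissible and sufficiently close to $p_*$. For every $S\subset\mathbb Z$ there are a bounded solution $u_S$ of (1.1), radial in $x$, and points $P_j=(0,z_j)$ such that, uniformly in $j$, $X$ and $S$,*

$$z_{j+1}-z_j=\frac{2\pi}{\omega}+o(1),\qquad u_S(X)=w(x)+(1+o(1))\sup_{j\in S}U_\varepsilon(X-P_j)+o(1).$$

*The supremum is $0$ if $S=\emptyset$. Moreover:*

*(a) If $S$ is periodic, so is $u_S$. In particular, $u_\emptyset$ is a small nonconstant periodic perturbation of $w$.*

*(b) If $S$ is finite, then $u_S$ converges exponentially to translates of $u_\emptyset$ as $z\to\pm\infty$.*

**Corollary.** *For these $n$ and $p$:*

*(i) There is a nonperiodic solution of (1.1) whose two ends are asymptotic to translates of one positive periodic solution.*

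*(ii) There is a continuum of pairwise noncongruent solutions that have no reflection symmetry in $z$ and are not asymptotically periodic at either end.*

*(iii) Translation in $z$ has positive topological entropy on a compact invariant set of solutions, in the topology of locally uniform convergence.*

*Proof.* For (i), take $S=\{0\}$. For the rest, take sets $S$ whose consecutive differences form an arbitrary sequence in $\{1,2\}^{\mathbb Z}$.

We have $u_S(P_j)\to\infty$ for $j\in S$, whereas $u_S\le C$ at distance at least $\sqrt\varepsilon$ from these points. So the sequence of differences on any interval can be read off from $u_S(0,\cdot)$, even after an error of size $1$. A reflection symmetry, or asymptotic periodicity, of $u_S$ therefore forces a reflection symmetry, or eventual periodicity, of the sequence. This gives (ii).

It also gives $2^k$ orbits that are uniformly separated within time $O(k)$. For fixed $p$ all these solutions are uniformly bounded, so their translates have compact closure. This proves (iii). ∎

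**Theorem B.** *Let $n\ge3$, and let $p$ be admissible and sufficiently close to $p_*$. Then (1.1) has a solution that is not periodic in $z$ and has the form*

$$u(x,z)=\mathcal U(x,\nu_1z,\nu_2z),\qquad \mathcal U\in C(\mathbb R^{n-1}\times\mathbb T^2),\quad \nu_2/\nu_1\notin\mathbb Q .$$

Thus Question 1 has a negative answer and Question 2 a positive one, already in the subcritical range. The analogues of both Korevaar–Kusner–Solomon theorems fail. We make no claim about subcritical exponents when $n\le6$, or about $p$ far from $p_*$.

**Method.** We place concentrated bumps on the axis of the front. Each acts on the front as a weak point source and kicks its single oscillating mode. A bump is in equilibrium when the Hamiltonian of [G] has the same value on both sides of it. If the oscillation is much larger than the kicks, bumps can sit at any set of crests, which gives Theorem A. If the two are comparable and the bumps are suitably spaced, the equilibrium equations are a small perturbation of the area-preserving Hénon map. Its invariant curves give Theorem B.

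Bubbles on a nonzero background, and the role of dimension six, are known for compact problems; see Bonheure–Casteras–Premoselli [BCP]. We use the inner–outer gluing technique of del Pino, Kowalczyk, Wei and their collaborators, and the familiar device of removing multipliers by local Pohozaev identities. A center manifold reduction followed by KAM theory is also the strategy of [PV1, PV2], although there it is carried out near $w$.

## 2. Preliminaries

All functions are radial in $x$. Constants are independent of $p$ near $p_*$ unless stated otherwise. We write $\langle Y\rangle=(1+|Y|^2)^{1/2}$ and $\mathcal E(u)=-\Delta u+u-u^p$.

**The front.** Exponents near $p_*$ are subcritical in dimension $n-1$. We use the following standard facts [K, CGNT]. The ground state $w$ is unique, $w(0)>1$, and $w\asymp\langle x\rangle^{-m/2}e^{-|x|}$. On radial functions, $L$ has trivial kernel and exactly one negative eigenvalue. Its eigenfunction $Z$ is positive, and we normalize $\|Z\|_2=1$.

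By the implicit function theorem these objects depend continuously on $p$. Hence there are $\gamma,\sigma>0$ with

$$\Omega:=(L|_{Z^\perp})^{1/2}\ge\gamma,\qquad w^p+Z+|\nabla Z|\le CW,\qquad W:=e^{-(1+\sigma)|x|}.$$

Let $\Pi$ be the orthogonal projection onto $Z^\perp$.

**Scales.** Let $\Gamma$ be the fundamental solution of $-\Delta$ in $\mathbb R^n$, and let $M=\int U^{p_*}$. Then $U\sim M\Gamma$ at infinity. Put $\mu=\min\{2,m/2\}$ and define $\varepsilon$ by

$$\frac{m^2}{4n}(p-p_*)\int U^{p_*+1}=\beta\varepsilon^\mu,\qquad 
\beta=\begin{cases}\frac m2Mw(0),&n\le5,\\ (2w(0)-1)M,&n=6,\\ -\int U^2,&n\ge7.\end{cases}\tag{2.1}$$

Admissibility says exactly that this has a solution $\varepsilon>0$. Set

$$\delta=M\varepsilon^{m/2},\quad \kappa=Z(0)\delta,\quad \rho=|\log\varepsilon|^{-1},\quad D=\delta\rho^{-n-1},\quad A=\delta\rho^{-2n-3}.$$

Then $D=o(A)$, $D^2=\rho A\delta$, $A^2=O(\rho\delta)$ and $A^3=O(\rho\delta^2)$.

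**Complex parameters.** We allow complex values in order to obtain derivative bounds from Cauchy's estimates. Powers are principal branches, and all pairings are bilinear. We use the following principle.

**(F)** Suppose a holomorphic map, depending holomorphically on parameters, sends the open unit ball of a Banach space into the ball of radius $1/4$. Then it has a unique fixed point, which is holomorphic in the parameters.

Indeed, its derivative has norm at most $1/3$ on the smaller ball. By uniqueness, the fixed point respects the symmetries of the map, including complex conjugation.

Write $\Lambda=X\cdot\nabla+\frac m2$, $\Psi_0=\Lambda U$, $\Psi_1=\partial_zU$, and $\|h\|_a=\operatorname{ess\,sup}\langle Y\rangle^a|h|$.

**Lemma 1.** *Let $a=m-\frac14$. If $\|h\|_{a+2}<\infty$, there are unique $\phi,c_0,c_1$ with $\|\phi\|_a<\infty$ and*

$$-\Delta\phi-p_*U^{p_*-1}\phi=h+1_{B_1}(c_0\Psi_0+c_1\Psi_1),\qquad \int_{B_1}\phi\Psi_i=0\quad(i=0,1).$$

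*They satisfy $\|\phi\|_a+\|\nabla\phi\|_{a+1}+|c_0|+|c_1|\le C\|h\|_{a+2}$.*

*Proof.* Since $0<a<m$, we have $\|\Gamma*h\|_a+\|\nabla\Gamma*h\|_{a+1}\le C\|h\|_{a+2}$. Since $U^{p_*-1}=O(\langle Y\rangle^{-4})$, the map $\phi\mapsto\Gamma*(U^{p_*-1}\phi)$ is compact for $\|\cdot\|_a$. The problem is therefore Fredholm of index zero.

If $h=0$, testing against $\Psi_i$ gives $c_i=0$. The integral equation then gives $\nabla\phi\in L^2$. Finite-energy solutions of the linearized equation are spanned by $\Lambda U$ and the first derivatives of $U$ [BE]. So $\phi\in\operatorname{span}(\Psi_0,\Psi_1)$, and orthogonality gives $\phi=0$. ∎

For the outer problem we allow a complex stretching of the axis. Let $J\in C^1(\mathbb R;\mathbb C)$, with $\|J-1\|_{C^1}$ below a small fixed constant. Put $z(s)=\int_0^sJ$ and $\partial_z=J^{-1}\partial_s$. Theorem A needs only $J=1$. Define

$$\|G\|=\operatorname{ess\,sup}|G|/W,\qquad |G(s)|_*=\|G(\cdot,s)\|_{L^2\cap L^\infty}.$$

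**Lemma 2.** *For $\|G\|<\infty$ set*

$$\eta(s)=\frac12\int_{\mathbb R}\Omega^{-1}e^{-\operatorname{sgn}(s-s')(z(s)-z(s'))\Omega}\,\Pi G(s')\,J(s')\,ds'.\tag{2.2}$$

*Then $\eta(s)\perp Z$ and $(-\partial_z^2+L)\eta=\Pi G$. The function $\eta$ is holomorphic in $(G,J)$, and*

$$\sup_x(|\eta|+|\nabla\eta|)(x,s)\le C\operatorname*{ess\,sup}_{s'}e^{-c|s-s'|}|G(s')|_*,\tag{2.3}$$

$$|\eta|+|\nabla\eta|\le C\|G\|\,w.\tag{2.4}$$

*Proof.* The spectral theorem gives the weak equation, holomorphy, and the bound

$$\|\eta(s)\|_2\le C\int e^{-\gamma|s-s'|/2}\|G(s')\|_2\,ds'.$$

Interior $W^{2,q}$ estimates then give (2.3).

Let $T_t$ be the operator in the variable $s$ with kernel $(4\pi t)^{-1/2}e^{-(z(s)-z(s'))^2/4t}J(s')$. Since $\operatorname{Re}(z(s)-z(s'))^2\ge\frac12(s-s')^2$, these operators are uniformly bounded on $L^\infty$. For real $J$, inverting $1-\Delta$ gives

$$\eta=\int_0^\infty e^{-t}e^{t\Delta_x}T_t\,(pw^{p-1}\eta+\Pi G)\,dt.$$

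This identity persists for complex $J$ by analytic continuation along $\operatorname{Re}J+\zeta\operatorname{Im}J$. Thus $\bar\eta=\sup_s|\eta|$ satisfies

$$\bar\eta\le C(1-\Delta_x)^{-1}(w^{p-1}\bar\eta+\|G\|W).$$

Now $(1-\Delta_x)^{-1}e^{-a|x|}$ is $O(e^{-a|x|})$ for $0\le a<1$, and $O(w)$ for $a>1$. Starting from $\bar\eta\le C\|G\|$, finitely many iterations give $\bar\eta\le C\|G\|w$. Interior estimates bound the gradient. These uniform bounds also give holomorphy in the norm of (2.4). ∎

## 3. One bubble on a given background

Fix a smooth radial cutoff $\chi$ at scale $\rho$, equal to $1$ on $B_\rho$ and supported in $B_{2\rho}$. Put $R_0=2\nabla\chi\cdot\nabla\Gamma+\Gamma\Delta\chi$. This function is radial, with $|R_0|\le C\rho^{-n}$ and $\int R_0=1$.

**Proposition 3.** *For complex $b$ with $\|b-w\|_{C^1(\bar B_{2\rho})}<\rho$, there are functions $V[b]\in C^1$ and $R[b],\mathcal M[b]\in L^\infty$, supported in $\bar B_{2\rho}$. They are holomorphic in $b$, real for real $b$, and commute with $z\mapsto-z$. They satisfy:*

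*(i) $\mathcal E(b+V)=\mathcal E(b)-R+\mathcal M$.*

*(ii) $V=(1+O(\rho^{1/4}))\chi U_\varepsilon$ and $R=\delta\,(R_0+O(\rho^{1/4-n}))$.*

*(iii) If $b$ is real, $\mathcal E(b)=R[b]$, and $\int\mathcal M\,\partial_z(b+V)=0$, then $\mathcal M=0$.*

*Proof.* Put $Y=X/\varepsilon$ and $d=\varepsilon\langle Y\rangle$. The unknowns are $(t,h)$ with

$$|t-1|<\rho^{1/2},\qquad \|h\|_{n-1/4}<\varepsilon^{1/4}.$$

Let $\phi,c_0,c_1$ be given by Lemma 1, and set $v(X)=\varepsilon^{-m/2}(U_t+\phi)(Y)$. Then

$$|\phi|+\langle Y\rangle|\nabla\phi|\le Cd^{1/4}U.\tag{3.1}$$

So $v=(1+O(\rho^{1/4}))U_\varepsilon$ on $B_{2\rho}$. In particular, $b$ and $v$ lie in a narrow sector about the positive real axis.

*Step 1: the equation for $h$.* Define

$$\hat h=\varepsilon^{\frac{n+2}2}1_{\{|X|<\rho\}}\big[(b+v)^p-b^p-v\big]-U_t^{p_*}-p_*U^{p_*-1}\phi .$$

We claim that

$$|\hat h|\le C\rho^{1/4}d^{1/4}\langle Y\rangle^{-n},\quad\text{that is,}\quad \|\hat h\|_{n-1/4}\le C\rho^{1/4}\varepsilon^{1/4}.\tag{3.2}$$

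For $|X|\ge\rho$ we have $|\hat h|\le C(1+d^{1/4})\langle Y\rangle^{-n-2}$ and $\langle Y\rangle\ge\rho/\varepsilon$, which gives the claim.

For $|X|<\rho$ we have $\varepsilon\le d\le2\rho$, and we split $\hat h$ into three terms.

- Since $|p-p_*|\le C\varepsilon^{1/2}$ and $|\log v|\le C|\log\varepsilon|$,
$$\varepsilon^{\frac{n+2}2}|v^p-v^{p_*}|\le C\varepsilon^{1/2}|\log\varepsilon|\,\langle Y\rangle^{-n}.$$
- We have $|(b+v)^p-b^p-v^p-v|\le C(|v|+|v|^{p-1}1_{\{|v|\ge1\}})$. Also, $|v|\ge1$ implies $\langle Y\rangle\le C\varepsilon^{-1/2}$. After multiplication by $\varepsilon^{(n+2)/2}$, this term is at most
$$C\varepsilon^2\langle Y\rangle^{-m}+C\varepsilon^{m/2}\langle Y\rangle^{-4}1_{\{|v|\ge1\}}\le C(d^2+\varepsilon^{1/2})\langle Y\rangle^{-n}.$$
- By (3.1),
$$|(U_t+\phi)^{p_*}-U_t^{p_*}-p_*U^{p_*-1}\phi|\le C(d^{1/2}+\rho^{1/2}d^{1/4})\langle Y\rangle^{-n}.$$

These bounds prove (3.2).

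*Step 2: the equation for $t$.* Let $u=b+v$, $B=B_{\sqrt\varepsilon}$ and $F(u)=\frac{u^{p+1}}{p+1}-\frac{u^2}2$. Define

$$Q=\frac{m(p_*-p)}{2(p+1)}\int_Bu^{p+1}-\int_Bu^2-\int_{\partial B}\Big[\Lambda u\,\partial_\nu u-\sqrt\varepsilon\big(\tfrac12\nabla u\cdot\nabla u-F(u)\big)\Big].$$

For real $u\in W^{2,q}$, Pohozaev's identity reads $Q=\int_B\mathcal E(u)\Lambda u$.

On $B$ we have $d\le2\sqrt\varepsilon$ and $|v|\ge c$. Therefore

$$\int_Bu^{p+1}=\int U^{p_*+1}+O(\varepsilon^{1/8}),\qquad 
\int_Bu^2=\begin{cases}\varepsilon^2\big(t^2\int U^2+O(\varepsilon^{1/8})\big),&n\ge6,\\ O(\varepsilon^{(m+1)/2}),&n\le5.\end{cases}$$

In $C^1$ near the unit sphere, $u(\sqrt\varepsilon\,\cdot)=w(0)+Mt^{m/2}\Gamma+O(\rho)$. In the boundary integral, the terms quadratic in $\Gamma$ cancel and $F$ contributes $O(\varepsilon^{n/2})$. That integral therefore equals

$$-\tfrac m2Mw(0)(t\varepsilon)^{m/2}+O(\rho\varepsilon^{m/2}).$$

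For $n=6$ we have $\int U^2=M$. So in every dimension (2.1) gives

$$Q=\beta\varepsilon^\mu\,(t^\mu-1+O(\rho)).$$

Consequently $\hat t:=t-Q/(\mu\beta\varepsilon^\mu)=1+O(\rho)$.

*Step 3: conclusion.* By (F), the map $(t,h)\mapsto(\hat t,\hat h)$ has a unique fixed point. At this point $Q=0$ and

$$-\Delta v=1_{B_\rho}[(b+v)^p-b^p-v]+\mathcal M,\qquad \mathcal M=\varepsilon^{-\frac{n+2}2}\big(1_{B_1}(c_0\Psi_0+c_1\Psi_1)\big)(Y).$$

Thus (i) holds with $V=\chi v$ and

$$R=2\nabla\chi\cdot\nabla v+v\Delta\chi+1_{B_{2\rho}\setminus B_\rho}\big[(b+V)^p-b^p-V\big].$$

On $B_{2\rho}\setminus B_\rho$, estimate (3.1) gives $|v-\delta\Gamma|+\rho|\nabla(v-\delta\Gamma)|\le C\delta\rho^{1/4-m}$. This proves (ii).

Under the hypotheses of (iii), $u=b+V$ satisfies $\mathcal E(u)=\mathcal M$. Hence $\int\mathcal M\Lambda u=Q=0$ and $\int\mathcal Mu_z=0$. Since $\varepsilon^{m/2}u(\varepsilon\,\cdot)\to U$ in $C^1(\bar B_1)$, these are two linear equations for $(c_0,c_1)$ whose normalized matrix tends to $(\int_{B_1}\Psi_i\Psi_j)$. That matrix is invertible, so $c_0=c_1=0$. ∎

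## 4. The outer problem

For a point $P_j=(0,z_j)$, let $V_j[b]$ and $R_j[b]$ be the functions of Proposition 3 centered at $P_j$. We seek $b=w+\psi$ with $\mathcal E(b)=\sum_jR_j[b]$. Equivalently,

$$(-\partial_z^2+L)\psi=\hat G(\psi):=N(\psi)+\sum_jR_j[w+\psi],\qquad N(\psi)=(w+\psi)^p-w^p-pw^{p-1}\psi .$$

We divide space into slabs, called cells. Each cell contains at most one ball $B_{2\rho}(P_j)$, and no such ball meets a cell boundary. Given $G$, we put $\psi=e(z)Z(x)+\eta$, where $\eta$ is (2.2) and $e$ solves, separately in each cell,

$$e''+\omega^2e=-g,\qquad g=\int GZ\,dx.\tag{4.1}$$

If $G=\hat G(\psi)$, the outer equation holds in each cell. Only $e$ and $e'$ can jump between cells.

We will always have $|\psi|+|\nabla\psi|\le CAw$ in each cell. Then

$$\|N(\psi)\|\le CA^2,\qquad\|\hat G(\psi)\|\le C\delta\rho^{-n}=o(D).\tag{4.2}$$

Cauchy's estimate for $R$ and the bound $|N'(\psi)|\le CAw^{p-1}$ give, in each cell,

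$$|\hat G(\psi)-\hat G(\tilde\psi)|_*\le CA\|\psi-\tilde\psi\|_{C^1(\text{cell})}.\tag{4.3}$$

By Proposition 3(ii), for any $C^1$ function $f$,

$$\int_{\pm(z-z_j)>0}R_jf=\tfrac12\delta f(P_j)+O\big(\rho^{1/4}\delta\|f\|_{C^1(B_{2\rho}(P_j))}\big).\tag{4.4}$$

Define the Hamiltonian

$$H_u(z)=\int_{\mathbb R^{n-1}}\big(\tfrac12u_z^2-\tfrac12\nabla_xu\cdot\nabla_xu+F(u)\big)\,dx.$$

Expanding about $w$, we find that $H=H_b$ satisfies

$$H=H_w+\tfrac12(e'^2+\omega^2e^2)+\tfrac12\int\big(\eta_z^2-(\Omega\eta)^2\big)dx+\int\!\!\int_0^\psi N(t)\,dt\,dx.\tag{4.5}$$

The last term is $O(A^3)$.

**Lemma 4.** *Suppose $b$ is real and solves the outer equation in a cell. If the cell has no bubble, then $H$ is constant in it. If it has a bubble, and $H$ has the same value at its two ends, then $\mathcal E(b+V_j[b])=0$ in the cell.*

*Proof.* Integration by parts gives $H_u'=-\int\mathcal E(u)u_z\,dx$, which proves the first statement. For the second, $u=b+V_j[b]$ satisfies $\mathcal E(u)=\mathcal M$ and equals $b$ near the ends of the cell. Thus $\int\mathcal Mu_z=0$, and Proposition 3(iii) applies. ∎

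## 5. Proof of Theorem A

Take $J=1$. For each $j\in\mathbb Z$ the unknowns are a real function $G_j$ on $\mathbb R^{n-1}\times(0,1)$ with $|G_j|\le DW$, and numbers $\ell_j,A_j,\theta_j$ with

$$\omega\ell_j\in[2\pi-1,2\pi+1],\qquad A_j\in[A/2,2A],\qquad\theta_j\in[\pi/4,3\pi/4].$$

Give each $G_j$ the weak-* topology. The product $\mathcal X$ of all these sets is convex, compact and metrizable.

Put $s_0=0$, $s_{j+1}=s_j+\ell_j$, $z_j=s_j+\theta_j/\omega$, and $G(x,s_j+t\ell_j)=G_j(x,t)$. The $j$th cell is $s_j<z<s_{j+1}$. It carries a bubble at $P_j$ exactly when $j\in S$. In this cell set

$$e(z)=A_j\sin\omega(z-s_j)-\frac1\omega\int_{s_j}^z\sin\omega(z-s)\,g(s)\,ds.$$

Together with (2.4), this gives $|\psi|+|\nabla\psi|\le CAw$. Let $H_*=H_w+\frac12\omega^2A^2$. To the unknowns $\ell_j,A_j,\theta_j$ we associate, respectively, the residuals

$$F^1_j=e(s_{j+1}-),\qquad F_j^2=H(s_j+)-H_*,\qquad F_j^3=\begin{cases}e'(s_{j+1}-)-\omega A_{j+1},&j\in S,\\ \theta_j-\pi/2,&j\notin S.\end{cases}$$

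Define a map on $\mathcal X$ as follows. Replace $G$ by $\hat G(\psi)$, read in the cell coordinates. Replace each scalar unknown $\xi$, with residual $F$, by the point of its interval nearest to $\xi-F$. By (4.2), this maps $\mathcal X$ into itself.

The map is continuous. Along a convergent sequence in $\mathcal X$, the cells converge and $G$ converges weak-*. By (2.2) and the interior $W^{2,q}$ bounds, $\eta$ converges in $C^1_{\rm loc}$. In cell coordinates, $e$ converges in $C^1$ on each cell. Hence $\hat G$ converges in $L^1_{\rm loc}$, and the residuals converge by dominated convergence.

The Schauder–Tychonoff theorem gives a fixed point. There a residual must vanish, provided it is negative when its unknown is at the left endpoint and positive when its unknown is at the right endpoint. We check this in order.

1. We have $F_j^1=A_j\sin\omega\ell_j+O(D)$. Hence $F_j^1=0$ and $\omega\ell_j=2\pi+O(D/A)$ for all $j$.
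2. By (4.5), $F_j^2=\frac12\omega^2(A_j^2-A^2)+O(D^2+A^3)$. Hence $F_j^2=0$ and $A_j=A+O(\rho\delta)$ for all $j$.
3. For $j\in S$, the first two steps, (4.2) and (4.4) give
$$F_j^3=\omega A_j\cos\omega\ell_j-\omega A_{j+1}-\int_{s_j}^{s_{j+1}}\cos\omega(s_{j+1}-s)\,g(s)\,ds=-\kappa\cos\theta_j+o(\delta).$$
Hence $F_j^3=0$ and $\theta_j=\pi/2+o(1)$. For $j\notin S$ we get $\theta_j=\pi/2$.

By step 1, $e$ is continuous. By (4.5),

$$H(s_{j+1}-)-H(s_{j+1}+)=\tfrac12\big(e'(s_{j+1}-)^2-\omega^2A_{j+1}^2\big).\tag{5.1}$$

If $j\notin S$, then $H=H_*$ throughout cell $j$, so the left side vanishes. Since $e'(s_{j+1}-)>0$, the derivative $e'$ is continuous at $s_{j+1}$.

If $j\in S$, then $e'$ is continuous there by step 3. Now (5.1) gives $H(s_{j+1}-)=H_*=H(s_j+)$, so Lemma 4 applies.

Thus $u_S=w+\psi+\sum_{j\in S}V_j$ is $C^1$ and solves the equation in every cell. It is therefore a smooth entire solution. Positivity, decay and the stated expansion follow from $|\psi|\le CAw$ and Proposition 3(ii).

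**Proof of (a).** If $S+k=S$, apply the fixed point theorem on the closed convex invariant subset of $k$-periodic sequences in $\mathcal X$. For $S=\emptyset$ take $k=1$, and call the resulting cell length $\tilde\ell$.

**Proof of (b).** Fix $k$, and let $\tilde\psi=u_\emptyset(x,z-s_k)-w$, with source $\tilde G$. Put

$$\mathfrak m=\sup_{x,z}e^{-c|z-s_k|}\big(|\psi-\tilde\psi|+|\nabla(\psi-\tilde\psi)|\big),\qquad \mathfrak g=\operatorname*{ess\,sup}_ze^{-c|z-s_k|}|G(z)-\tilde G(z)|_* .$$

Since $S$ is finite, (4.3) gives $\mathfrak g\le CA\mathfrak m+C_Se^{-c|s_k|}$.

By (2.3), $\eta-\tilde\eta$ is bounded by $C\mathfrak g$ in the weighted $C^1$ norm. At $s_k$ we have $e=\tilde e=0$, both Hamiltonians equal $H_*$, and $e',\tilde e'\ge\omega A/2$. So (4.5) gives $A|e'-\tilde e'|(s_k)\le CD\mathfrak g$. Equation (4.1) now gives $\mathfrak m\le C\mathfrak g$, and hence $\mathfrak m\le C_Se^{-c|s_k|}$.

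The zeros of $\tilde e$ are transversal, so $|\ell_k-\tilde\ell|\le C\mathfrak m/A$. Therefore $s_k-k\tilde\ell$ converges exponentially as $k\to\pm\infty$, and (b) follows. ∎

## 6. Proof of Theorem B

Let $\ell=(4k+1)\pi/\omega$. The large integer $k$ is fixed first, and then $p\to p_*$. Constants $C_k$ may depend on $k$.

### 6.1 The interaction kernel

Let $\operatorname{Re}\zeta\ge1$. By elliptic regularity, $e^{-\zeta\Omega}\Pi f$ and its first derivatives in $(x,\zeta)$ are bounded by $Ce^{-\gamma\operatorname{Re}\zeta}\|f\|_2$. Define $\xi(\zeta)\in Z^\perp$ by $\langle\xi(\zeta),f\rangle=(e^{-\zeta\Omega}\Pi f)(0)$. Then

$$\langle\xi(\zeta),\xi(\zeta')\rangle=\mathcal K(\zeta+\zeta'),\qquad\mathcal K(\zeta)=\int_{[\gamma,\infty)}e^{-(\zeta-2)\nu}\,d\varrho(\nu),$$

where $\varrho$ is the spectral measure of $\xi(1)$ for $\Omega$. Put

$$\tau=-\frac{2\mathcal K'(\ell)}{\omega Z(0)^2}.$$

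Then $\tau\to0$ as $k\to\infty$, uniformly in $p$.

We also have $\tau\ge c_k>0$ uniformly in $p$. To see this, choose $f_0\in C_c^\infty$ with $f_0(0)=1$ and small $L^2$ norm. Truncate $\Pi f_0$ spectrally at a large fixed level. This gives $f$ with bounded spectral support and $f(0)\ge\frac12$. Since $f(0)=\langle\xi(\ell/2),e^{\ell\Omega/2}f\rangle$, we get $\mathcal K(\ell)\ge c_k$. Finally, $-\mathcal K'(\ell)\ge\gamma\mathcal K(\ell)$.

### 6.2 Reduction to a recurrence

Let $\mathbb D$ be the open unit ball of $\ell^\infty(\mathbb Z;\mathbb C^3)$, with the maximum norm. Write its elements as $\mathbf y=(y_j,y_j',y_j'')_j$, where the primes are only labels. Define

$$a_j=\tau(y_j-\tfrac32),\qquad q_j=\tau^2\big(\tfrac12(y_{j+1}-y_{j-1})+y_j'\big),\qquad \omega\lambda_j=\tau(y_j+y_{j+1}-3+y_j'').$$

Take an even $\chi_0\in C_c^\infty(-1,1)$ with integral $1$, and set

$$J(s)=1+\sum_j\lambda_j\chi_0\big(s-(j+\tfrac12)\ell\big).$$

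The $j$th cell is $|s-j\ell|<\ell/2$. It carries a bubble at $s=j\ell$, near which $J=1$. The centers $z_j=z(j\ell)$ satisfy $z_{j+1}-z_j=\ell+\lambda_j$, and the cell boundaries lie at the midpoints $(z_j+z_{j+1})/2$.

In cell $j$, solve (4.1) with the following data at the center, where $e'=\partial_ze$:

$$e=\frac{\kappa a_j}{2\omega},\qquad e'=\frac{\kappa q_j}2.$$

For $\|G\|<D$ we have $|\psi|+|\nabla\psi|\le C_kDw\le Aw$. By (4.2) and (F), the equation $G=\hat G(\psi)$ has a unique solution in this ball, holomorphic in $\mathbf y\in\mathbb D$.

Let $H_j^+$ and $H_j^-$ be the values of $H$ at the right and left ends of cell $j$. Let

$$\mathcal T_j=\frac4{Z(0)^2}\sum_{i\le j<i'}\mathcal K(z_{i'}-z_i),$$

and let $\mathcal T^0$ be its value when all $\lambda_i$ vanish. Define

$$E_j^\pm=\frac1{\tau^2}\Big(\frac8{\kappa^2}(H_j^\pm-H_w)-1+\mathcal T^0\Big)+\frac{15}4,\qquad E_j^0=\frac{2}{\kappa\tau}\,(e'_{\rm left}-e'_{\rm right})\big|_{s=(j+1/2)\ell}.$$

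To measure dependence on distant coordinates, we use the Hölder norm familiar from symbolic dynamics. For a holomorphic function $\Phi$ on $\mathbb D$, let $\operatorname{var}_K\Phi$ be the supremum of $|\Phi(\mathbf y)-\Phi(\tilde{\mathbf y})|$ over pairs that agree for $|i|\le K$. Put

$$\|\Phi\|_\vartheta=\sup|\Phi|+\sup_{K\ge0}\vartheta^{-K}\operatorname{var}_K\Phi .$$

Write $\Phi_j$ for $\Phi$ composed with the shift by $j$.

**Proposition 5.** *Let $\vartheta\in(0,1)$ and $\epsilon_1>0$. For large $k$, and then for $p$ close to $p_*$, the system $E_j^\pm=E_j^0=0$ $(j\in\mathbb Z)$ is equivalent to*

$$y_{j+1}+y_{j-1}=y_j-y_j^2+\Phi^1_j(\mathbf y),\qquad y_j'=\Phi_j^2(\mathbf y),\qquad y_j''=\Phi_j^3(\mathbf y),\tag{6.1}$$

*where $\|\Phi^i\|_\vartheta\le\epsilon_1$. The system is real, and it is equivariant under the reversal*

$$(y_j,y_j',y_j'')\mapsto(y_{-j},-y_{-j}',y''_{-j-1}).$$

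*Each real solution in $\mathbb D$ gives a solution $u=w+\psi+\sum_jV_j$ of (1.1).*

*Proof. Step 1: the limit $p\to p_*$.* By (4.2) and (4.4), near the right (upper sign) and left (lower sign) ends of cell $j$,

$$e=\frac\kappa{2\omega}\Big(a_j\cos\omega(z-z_j)+(q_j\mp1)\sin\omega(z-z_j)+O(C_k\rho^{1/4})\Big)\quad\text{in }C^1.\tag{6.2}$$

Since $\omega\ell/2\equiv\pi/2\pmod{2\pi}$, this gives

$$\tau E_j^0=(2+q_{j+1}-q_j)\sin\frac{\omega\lambda_j}2-(a_j+a_{j+1})\cos\frac{\omega\lambda_j}2+O(C_k\rho^{1/4}).\tag{6.3}$$

At $s=(j+\frac12)\ell$, split (2.2) into the parts $\eta^-$ and $\eta^+$ coming from $s'<s$ and $s'>s$. Then $\eta_z=\Omega\eta^+-\Omega\eta^-$, so

$$\int\big(\eta_z^2-(\Omega\eta)^2\big)dx=-\langle2\Omega\eta^-,2\Omega\eta^+\rangle.$$

Pair $2\Omega\eta^\pm$ with an arbitrary $f\in L^2$, and use (4.2), (4.4) and §6.1. Up to errors $O(C_k\rho^{1/4}\delta)$ in $L^2$, we obtain

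$$2\Omega\eta^-=\delta\sum_{i\le j}\xi(z-z_i),\qquad2\Omega\eta^+=\delta\sum_{i>j}\xi(z_i-z).$$

Substituting in (4.5) gives, with errors $O(C_k\rho^{1/4})$,

$$\frac8{\kappa^2}(H_j^+-H_w)=a_j^2+(1-q_j)^2-\mathcal T_j,\qquad\frac8{\kappa^2}(H_j^--H_w)=a_j^2+(1+q_j)^2-\mathcal T_{j-1}.\tag{6.4}$$

*Step 2: the explicit terms for large $k$.* The term $i=j$, $i'=j+1$ contributes

$$-2\tau\omega\lambda_j+O(\tau^2e^{-\gamma\ell/2})$$

to $\mathcal T_j-\mathcal T^0$. For $\operatorname{Re}\zeta\ge\ell$ we have $|\mathcal K'(\zeta)|\le C\tau e^{-\gamma(\operatorname{Re}\zeta-\ell)}$. Hence, for $l\ge2$, the $l$ terms with $i'-i=l$ together contribute $O(l^2\tau^2e^{-\gamma l\ell/4})$. They depend only on coordinates within distance $l$ of $j$.

So the explicit parts of (6.3) and (6.4) give

$$\begin{aligned}E_j^+&\simeq\tau^{-2}(a_j^2-2q_j+2\tau\omega\lambda_j)+\tfrac{15}4,\\ E_j^-&\simeq\tau^{-2}(a_j^2+2q_j+2\tau\omega\lambda_{j-1})+\tfrac{15}4,\\ E_j^0&\simeq y_j''.\end{aligned}\tag{6.5}$$

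For $j=0$, the errors made here tend to zero in $\|\cdot\|_\vartheta$ as $k\to\infty$, uniformly in $p$.

*Step 3: the errors of Step 1 are small in $\|\cdot\|_\vartheta$.* Suppose $\mathbf y$ and $\tilde{\mathbf y}$ agree for $|i|\le K$. Then $a_j$, $q_j$ and $J$ agree in the cells $|j|<K$.

For these cells let $d_j=\operatorname{ess\,sup}_{\text{cell }j}|G-\tilde G|_*$. For the other cells put $d_j=D$. Let $\vartheta_0=e^{-c\ell}$, with $c\le\gamma/5$ as in (2.3), and put $\bar d_j=\sup_i\vartheta_0^{|i-j|}d_i$.

The two kernels in (2.2) coincide when $s$ and $s'$ both lie in the cells $|j|<K$. Apply (2.3) to $G-\tilde G$ restricted to these cells, and separately to $G$ and $\tilde G$ outside them. With (4.1) and (4.3), this gives

$$\|\psi-\tilde\psi\|_{C^1(\text{cell }j)}\le C_k\bar d_j,\qquad d_j\le C_kA\,\bar d_j\le\tfrac12\bar d_j\qquad(|j|<K).$$

Since $\vartheta_0^{|j|}\bar d_j\le\bar d_0$, we get $\bar d_0\le\max\{D\vartheta_0^K,\frac12\bar d_0\}$. Hence

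$$\|\psi-\tilde\psi\|_{C^1(\text{cell }j)}\le C_kD\vartheta_0^{K-|j|}.\tag{6.6}$$

By (4.5), $H$ is a $C_kD$-Lipschitz function of $\psi\in C^1$ on the set under consideration. The errors in (6.3) and (6.4) at $j=0$ therefore satisfy

$$\operatorname{var}_K\le C_k\min\{\rho^{1/4},\rho^{-2n-2}\vartheta_0^K\}\le C_k\rho^{1/8}\vartheta_0^{K/(16n+18)}.$$

Take $k$ so large that $\vartheta_0^{1/(16n+18)}\le\vartheta$. Since $\tau\ge c_k$, these errors contribute at most $C_k\rho^{1/8}$ to (6.5) in the norm $\|\cdot\|_\vartheta$.

*Step 4: the recurrence.* Insert the definitions of $a_j,q_j,\lambda_j$ in (6.5). This gives $E_j^0\simeq y_j''$ and

$$\tfrac12(E_j^++E_j^-)-E_j^0-E_{j-1}^0\simeq y_{j+1}+y_{j-1}-y_j+y_j^2,$$

$$\tfrac14(E_j^--E_j^+)+\tfrac12(E_j^0-E_{j-1}^0)\simeq y_j'.$$

These combinations all vanish exactly when all $E_j^\pm,E_j^0$ vanish. This proves (6.1).

The construction commutes with shifts and with $s\mapsto-s$. The latter acts on $\mathbf y$ by the stated reversal. It sends $E_j^\pm$ to $E_{-j}^\mp$ and $E_j^0$ to $E^0_{-j-1}$, which gives the equivariance.

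*Step 5: real solutions.* For a real solution all the $H_j^\pm$ coincide, so $\mathcal E(u)=0$ in every cell by Lemma 4. At an interface, $\eta$, $\nabla\eta$, $e'$ and $H$ are continuous. By (6.2), both one-sided values of $e$ lie in $[-\kappa/\omega,-\kappa/(4\omega)]$. On that interval (4.5) gives

$$\partial H/\partial e=\omega^2e+O(A^2)<0.$$

So $e$ is continuous too, and $u$ is an entire solution. ∎

### 6.3 Reduction to a map of the plane

Let $\chi_1:\mathbb R\to[-\frac12,\frac12]$ be smooth, odd and compactly supported, with $\chi_1(y)=y$ for $|y|\le\frac14$. Modify (6.1) by replacing $y_j^2$ with $\chi_1(y_j)^2$, and by applying $\chi_1$ to every coordinate in the argument of $\Phi=(\Phi^1,\Phi^2,\Phi^3)$. The modified system is defined for all real sequences and is still reversible. Put

$$\mathcal P_0(a,b)=(b,\;b-b^2-a),\qquad\mathcal R(a,b)=(b,a).$$

**Lemma 6.** *Given $r\ge3$, there are $\Theta>1$ and $\vartheta\in(0,1)$ such that the following holds when $\|\Phi\|_\vartheta$ is small. For each $(y_0,y_1)\in\mathbb R^2$, the modified system has a unique solution with $|\mathbf y_j|=O(\Theta^{|j|})$. Each $\mathbf y_j$ is a $C^r$ function of $(y_0,y_1)$. The map $\mathcal P(y_0,y_1)=(y_1,y_2)$ satisfies*

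$$(y_j,y_{j+1})=\mathcal P^j(y_0,y_1),\qquad\mathcal R\mathcal P\mathcal R=\mathcal P^{-1},\qquad\|\mathcal P-\mathcal P_0\|_{C^r([-1/4,1/4]^2)}\le C\|\Phi\|_\vartheta .$$

*Proof.* We use the Lyapunov–Perron method. Setting distant coordinates to zero and telescoping, write $\Phi=\sum_{K\ge0}\Phi^{(K)}$. Here $\Phi^{(K)}$ depends only on the coordinates $|i|\le K$, and $|\Phi^{(K)}|\le\vartheta^{K-1}\|\Phi\|_\vartheta$.

Let $|\mathbf v|_s=\sup_j\Theta^{-s|j-1/2|}|\mathbf v_j|$, and choose $\vartheta=\frac12\Theta^{-r-1}$. Apply Cauchy's estimates to each $\Phi^{(K)}$ and sum over $K$. For $s_i\ge1$ and $s=s_1+\dots+s_l\le r+1$, this gives

$$\big|d^l(\Phi_j\circ\chi_1)[\mathbf v^1,\dots,\mathbf v^l]\big|\le C\|\Phi\|_\vartheta\,\Theta^{s|j|}\prod_i|\mathbf v^i|_{s_i}.\tag{6.7}$$

Write the system as a fixed point problem with $y_0,y_1$ prescribed. To do so, solve the first equation for $y_{j+1}$ when $j\ge1$, and for $y_{j-1}$ when $j\le0$. In each norm $|\cdot|_s$ with $1\le s\le r+1$, the resulting map has Lipschitz constant at most $C_0\Theta^{-1}+C\|\Phi\|_\vartheta$, where $C_0$ depends only on $\chi_1$. This is at most $\frac12$ if $\Theta$ is large and $\|\Phi\|_\vartheta$ is small. Existence and uniqueness follow.

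Differentiate the Picard iterates $s$ times with respect to $(y_0,y_1)$. By (6.7), the $|\cdot|_s$ norm of the new derivative is at most half that of the old one, plus a polynomial in the norms of the lower derivatives. By induction on $s$, these derivatives are uniformly bounded for $1\le s\le r+1$. So the limit is $C^r$, and (6.7) gives the estimate for $\mathcal P-\mathcal P_0$. The two identities follow from uniqueness, applied to shifted and reversed solutions. ∎

### 6.4 An invariant curve

We use Moser's small twist theorem [Mo1] in its standard reversible form. For the reversible theory see [Mo2, Se], and for finite smoothness see [Pö, LQY]. Here $\mathbb T=\mathbb R/\mathbb Z$.

**Twist theorem.** *There are $r\ge3$ and $\epsilon_0>0$ with the following property. Let $0<|\beta_0|\le1$, and let*

$$(\theta,I)\mapsto(\theta+\alpha_0+\beta_0I+f_1,\;I+f_2),\qquad(\theta,I)\in\mathbb T\times[1,2],$$

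*be reversible with respect to $(\theta,I)\mapsto(-\theta,I)$. If $\|f_1\|_{C^r}+\|f_2\|_{C^r}\le\epsilon_0|\beta_0|$, the map has an invariant graph over $\mathbb T$. In a $C^3$ parametrization of this graph, the map is a rotation by a number $\alpha$ with $\operatorname{dist}(i\alpha,\mathbb Z)\ge c|i|^{-3/2}$ for some $c>0$ and all integers $i\ne0$.*

The Hénon map $\mathcal P_0$ has eigenvalues $e^{\pm i\pi/3}$ at the origin. These are not roots of unity of order at most four. The reversible Birkhoff normal form therefore gives a local coordinate $\zeta$ in which

$$\mathcal R\zeta=\bar\zeta,\qquad\mathcal P_0\zeta=\zeta e^{i(\pi/3+\beta_1|\zeta|^2)}+O(|\zeta|^4).$$

To check that $\beta_1\ne0$, substitute $y_j=a\cos j\varphi+a^2(b_0+b_2\cos2j\varphi)+O(a^3)$ in $y_{j+1}+y_{j-1}=y_j-y_j^2$. Order $a^2$ gives $b_0=-\frac12$ and $b_2=\frac14$. The first harmonic at order $a^3$ gives

$$2\cos\varphi=1-(2b_0+b_2)a^2+o(a^2)=1+\tfrac34a^2+o(a^2).$$

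Thus $\beta_1\neq0$.

In the coordinates $\zeta=\epsilon_2\sqrt I\,e^{2\pi i\theta}$, the twist has order $\epsilon_2^2$ and the remainder is $O(\epsilon_2^3)$ in $C^r$. Fix $\epsilon_2$ small. The twist theorem then applies to every $\mathcal R$-reversible map sufficiently $C^r$-close to $\mathcal P_0$.

Now take $\vartheta$ from Lemma 6, then take $\epsilon_1$ small, and finally take $k$ and $p$ as in Proposition 5. The map $\mathcal P$ has an invariant curve that surrounds the origin and lies in a small fixed annulus. Along its orbits $|y_j|\le\frac14$ and $|y_j'|,|y_j''|\le\epsilon_1$, so the cutoff is inactive.

### 6.5 The quasiperiodic solution

By Proposition 5, the point of the curve with parameter $\theta\in\mathbb T$ gives a solution $u_\theta$ of (1.1), with a bubble at the origin. By Lemma 6, holomorphy and (6.6), $u_\theta$ depends continuously on $\theta$, locally uniformly in $X$. By shift equivariance,

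$$u_{\theta+\alpha}(x,z)=u_\theta(x,z+\ell+\lambda_0(\theta)),\qquad\lambda_0\in C^3(\mathbb T).$$

The Fourier coefficients of $\lambda_0$ are $O(|i|^{-3})$. By the Diophantine condition, there are $T>0$ and a continuous function $h$ on $\mathbb T$ with

$$\ell+\lambda_0(\theta)=T+h(\theta+\alpha)-h(\theta).$$

Put $\tilde u_\theta(x,z)=u_\theta(x,z-h(\theta))$. Then $\tilde u_{\theta+\alpha}(x,z)=\tilde u_\theta(x,z+T)$. Consequently

$$\mathcal U(x,t_1,t_2)=\tilde u_{t_2-\alpha t_1}(x,Tt_1)$$

is continuous and $1$-periodic in both $t_1$ and $t_2$. It satisfies $\tilde u_0(x,z)=\mathcal U(x,z/T,\alpha z/T)$.

It remains to show that $u_0$ is not periodic. The invariant curve surrounds the origin in a fixed annulus, and $|y_0''|\le\epsilon_1$. So the oscillation of $\lambda_0$ over $\mathbb T$ is at least $c\tau\ge c_k$.

Suppose $u_0$ had a period $T_0$. The solution is bounded by a fixed constant outside the balls $B_{2\rho}(P_j)$, and it is very large at their centers. Hence there is an integer $l\ge1$ with $|z_j+iT_0-z_{j+il}|\le2\rho$ for all $i,j$. It follows that $|\lambda_0(il\alpha)-\lambda_0(0)|\le4\rho$ for all $i$. The points $il\alpha$ are dense in $\mathbb T$, so the oscillation of $\lambda_0$ is at most $8\rho$. This is impossible for $p$ close to $p_*$. ∎
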